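\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{geometry,enumitem}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}

\title{Rectifiability of absolutely continuous harmonic measure in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the one-phase problem for harmonic measure in the Heisenberg groups. Let $\omega$ be the harmonic measure of the sub-Laplacian in an arbitrary open subset of $\He^n$. We prove that if $\omega$ is absolutely continuous with respect to the Hausdorff measure $\HH^{2n+1}$ on a set of finite $\HH^{2n+1}$ measure, then it is intrinsically rectifiable on that set. We also prove that $\omega$ is singular with respect to $\HH^s|_E$ whenever $s>2n+1$ and $\HH^s(E)<\infty$.
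\end{abstract}

\section{Introduction}

The subject of this paper is the relation between the absolute continuity of harmonic measure and the geometry of the boundary. Let $\omega$ be the harmonic measure of a domain in $\R^d$. A conjecture posed by Bishop in 1992 \cite[Conjecture 10]{Bi} predicts that if $\omega|_E\ll\HH^{d-1}$ and $\HH^{d-1}(E)<\infty$, then $\omega|_E$ is rectifiable. This is known as the one-phase problem. It was solved by Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM}, by means of the theorems of Nazarov, Tolsa and Volberg on the Riesz transform \cite{NTV1,NTV2}.

For $s>d-1$, Azzam and Mourgoglou \cite{AM} and Tolsa \cite{T1} ruled out the mutual absolute continuity of $\omega$ and $\HH^s$ under capacity density conditions. More recently, Lloret and Tolsa \cite{LT} proved, for arbitrary open sets, that the ratio $\omega(B(x,r))/r^{d-1}$ can tend to zero in an almost monotone way only on an $\omega$-null set. Below the dimension $d-1$ there is less rigidity: for each $0<s<1$ there is a planar Cantor set on which $\omega$ is comparable to $\HH^s$ \cite{CJT}.

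Much less is known in the Heisenberg group $\He^n$, where the Laplacian is replaced by the sub-Laplacian and hypersurfaces have Hausdorff dimension
\[
N=2n+1.
\]
Absolute continuity of harmonic measure and solvability of the Dirichlet problem have been established in special classes of domains; see \cite{CGN,OV}. The converse direction, which is Bishop's problem in $\He^n$, has to our knowledge been open for every $n$. The Euclidean solution does not transfer, since no counterpart of \cite{NTV2} is available. Hoffman and Jaye \cite{HJ} do obtain rectifiability from singular integrals in $\He^1$, but for Ahlfors regular measures and from the boundedness of a whole class of operators. Moreover, the Riesz transform can be unbounded on intrinsic Lipschitz graphs in $\He^1$ \cite{CLY}.

We use the notion of rectifiability of Franchi, Serapioni and Serra Cassano \cite{FSS}. An \emph{$\He$-regular hypersurface} is locally the zero set of a continuous function whose horizontal gradient is continuous and does not vanish. A measure is \emph{$\He$-rectifiable} if it is absolutely continuous with respect to $\HH^N$ and is carried by countably many such hypersurfaces. Balls and Hausdorff measures refer to the Kor\'anyi metric. Our main result is the following.

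\begin{teo}\label{teo:main}
Let $\Omega\subset\He^n$, $n\geq1$, be an open set, and let $\omega$ be its harmonic measure with pole $o\in\Omega$. Let $s\geq N$, and let $E\subset\partial\Omega$ be a Borel set such that
\[
\omega(E)>0,\qquad \HH^s(E)<\infty,\qquad \omega|_E\ll\HH^s .
\]
Then $s=N$ and $\omega|_E$ is $\He$-rectifiable.
\end{teo}

No regularity, connectivity or capacity condition is imposed on $\Omega$. We also obtain a local statement that does not involve Hausdorff measures in its hypotheses. For a measure $\mu$ and a ball $B=B(x,r)$, write $r(B)=r$ and
\[
\Theta_\mu(B)=\Theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^N}.
\]

\begin{teo}\label{teo:local}
For every $\Lambda\geq1$ there is $\delta=\delta(n,\Lambda)>0$ with the following property. Let $\Omega$, $o$ and $\omega$ be as above, and let $B$ be a ball with $o\notin12B$ and $\omega(B)>0$. Suppose that the set
\[
G=\{x\in3B:\Theta_\omega(x,r)\leq\Lambda\,\Theta_\omega(B)\text{ for }0<r\leq8r(B)\}
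\]
satisfies $\omega(3B\setminus G)\leq\delta\,\omega(B)$. Then there is a Borel set $S\subset G$ such that $\omega(S)\geq\delta\,\omega(B)$, the measure $\omega|_S$ is $\He$-rectifiable, and $\lim_{r\to0}\Theta_\omega(x,r)$ exists and is positive for all $x\in S$.
\end{teo}

We build on the strategy of Lloret and Tolsa \cite{LT}. They start from a ball in which the density ratios are controlled outside a set of small harmonic measure. They delete the bad part of the boundary, at a cost bounded by its harmonic measure, and touch what remains with a ball. The touching point yields a much smaller ball whose density ratio has not degenerated. This is the input for Tolsa's rectifiability criterion \cite{T2}, which is stated in terms of the Riesz transform.

We keep the deletion and the touching point, with two changes. The deletion is done at all scales at once, by cancelling the harmonic measure in each Whitney ball of the complement of the good set. The touching ball is chosen so that the contact does not occur at one of its two characteristic points.

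The criterion, on the other hand, has to be replaced. We use a square function estimate for the Green function, in the spirit of Lewis and Vogel \cite{LV} and Hofmann, Le, Martell and Nystr\"om \cite{HLMN}; see \cite{LN} for a parabolic version. In $\R^d$ such estimates come from the identity $\Delta|\nabla u|^2=2|\nabla^2u|^2$ for harmonic $u$. In $\He^n$ there is an additional third order term, which has no sign. Our main new tool is a horizontal vector field $V$, of degree five in $u$ and its derivatives, such that for nonnegative harmonic $u$
\begin{equation}\label{eq:intro}
\dv V\geq c\,u\,|\nabla u|^2|\nabla^2u|^2,\qquad V=-\tfrac14|\nabla u|^4\nabla u\quad\text{on }\{u=0\}.
\end{equation}
Divergence identities that combine $|\nabla u|^2$ with the vertical derivative go back to the work of Jerison and Lee \cite{JL} on the CR Yamabe equation. At points of positive and finite upper density, \eqref{eq:intro} forces the blow-ups of the Green function to be piecewise linear. Together with the touching point argument, it also prevents the density from vanishing on almost all of $G$.

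The theorems have the following consequences. The second one is the Heisenberg version of the main theorem of \cite{LT}.

\begin{coro}\label{coro}
Let $\omega$ be the harmonic measure of an open set $\Omega\subset\He^n$.
\begin{enumerate}[label=\alph*)]
\item If $E\subset\partial\Omega$ is a Borel set, $\HH^N(E)<\infty$ and $\HH^N|_E\ll\omega$, then $\HH^N|_E$ is $\He$-rectifiable.
\item For $\omega$-almost every $x$ such that $\lim_{r\to0}\Theta_\omega(x,r)=0$, we have
\[
\limsup_{R\to0}\ \sup_{0<r<R}\frac{\Theta_\omega(x,r)}{\Theta_\omega(x,R)}=\infty .
\]
\end{enumerate}
\end{coro}

Section~2 contains the proof of the corollary and the background material. In Section~3 we prove \eqref{eq:intro} and derive from it the key Theorem \ref{teo:key}, which concerns a class of approximately harmonic functions. In Section~4 we delete the bad part of the boundary, which turns the Green function into a function of that class. In Section~5 we treat the points of positive and of vanishing density, and we complete the proofs of Theorems \ref{teo:main} and \ref{teo:local}.

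\section{Preliminaries}

The letters $C$ and $c$ denote positive constants that depend on $n$ and on the parameters fixed in each statement. Balls are open, and $\lambda B$ is the ball concentric with $B$ of radius $\lambda r(B)$. For a Radon measure $\mu$ we put
\[
\Theta^{s,*}_\mu(x)=\limsup_{r\to0}r^{-s}\mu(B(x,r)),\qquad \Theta^*_\mu=\Theta^{N,*}_\mu .
\]
We use the following standard estimates \cite[2.10.19]{Fe}, where $0<a<\infty$:
\begin{equation}\label{eq:dens}
\HH^s(\{\Theta^{s,*}_\mu=\infty\})=0,\qquad
\mu(S)\leq C_s\,a\,\HH^s(S)\quad\text{if }\Theta^{s,*}_\mu\leq a\text{ on }S.
\end{equation}

\subsection{Proof of Corollary \ref{coro} using Theorems \ref{teo:main} and \ref{teo:local}}

For a), let $E'\subset E$ be the set where the Radon--Nikodym derivative of $\HH^N|_E$ with respect to $\omega$ is positive. Then $\HH^N(E\setminus E')=0$, and $\omega$ and $\HH^N$ have the same null sets in $E'$. Apply Theorem \ref{teo:main} to $E'$.

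For b), put $K=15^{N+2}$ and call a ball $B$ doubling if $\omega(15B)\leq K\omega(B)$. If $x$ is not the center of arbitrarily small doubling balls, then $\Theta_\omega^{N+1,*}(x)=0$. Since $\HH^{N+1}$ is locally finite, such points form an $\omega$-null set by \eqref{eq:dens}. So, if b) fails, there are $m\geq1$ and a compact set $E\subset\supp\omega$ with $\omega(E)>0$ such that every $x\in E$ is the center of arbitrarily small doubling balls, $\Theta^*_\omega(x)=0$, and
\[
\Theta_\omega(x,r)\leq m\,\Theta_\omega(x,R)\qquad\text{for }0<r\leq R\leq1/m .
\]
Let $B$ be a small doubling ball centered in $E$. Then $E\cap3B$ lies in the set $G$ of Theorem \ref{teo:local}, with $\Lambda=mK$. It follows that
\[
\omega(3B\setminus E)\geq\delta\,\omega(B),
\]
for otherwise that theorem would give a set $S\subset3B\setminus E$ with $\omega(S)\geq\delta\omega(B)$. Given an open set $O\supset E$, the $5r$-covering lemma provides balls $B_i$ of this kind such that the $3B_i$ are disjoint subsets of $O$ and the $15B_i$ cover $E$. Hence $\omega(E)\leq K\delta^{-1}\omega(O\setminus E)$. This is impossible, since $\omega(O\setminus E)$ can be made arbitrarily small.

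\subsection{The Heisenberg group}

Let $J=\left(\begin{smallmatrix}0&I_n\\-I_n&0\end{smallmatrix}\right)$. The group $\He^n$ is $\R^{2n}\times\R$ with the product, dilations and norm
\begin{gather*}
(z,t)(z',t')=(z+z',\,t+t'+\tfrac12z\cdot Jz'),\\
D_r(z,t)=(rz,r^2t),\qquad\|(z,t)\|=(|z|^4+16t^2)^{1/4}.
\end{gather*}
The Kor\'anyi metric is $d(x,y)=\|x^{-1}y\|$. A ball of radius $r$ has Lebesgue measure $cr^{N+1}$, and integrals are taken with respect to Lebesgue measure unless another measure is indicated. The left invariant fields
\[
X_j=\partial_{z_j}+\tfrac12\sum_iz_iJ_{ij}\partial_t\quad(1\leq j\leq2n),\qquad T=\partial_t
\]
satisfy $[X_i,X_j]=J_{ij}T$ and $[X_i,T]=0$. We write
\[
\nabla=(X_1,\dots,X_{2n}),\qquad\dv W=\sum_jX_jW_j,\qquad\Delta=\sum_jX_j^2,
\]
and $\nabla^k\phi$ is the array of all the derivatives $X_{i_1}\cdots X_{i_k}\phi$, with its Euclidean norm. With the notation $\{\phi,\psi\}=\nabla\phi\cdot J\nabla\psi$, the commutation relations give
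\begin{align}
\dv(\phi J\nabla\psi)&=\{\phi,\psi\}+n\,\phi\,T\psi,\label{eq:comm1}\\
\Delta X_j\phi&=X_j\Delta\phi+2\sum_iJ_{ij}X_iT\phi.\label{eq:comm2}
\end{align}
A horizontal segment is a curve $\theta\mapsto x\,(\theta e,0)$ with $e\in\R^{2n}$. Any two points of a connected open set can be joined inside it by finitely many horizontal segments.

For $p\in\R^{2n}$, the function $\ell_p(z,t)=p\cdot z$ is a group homomorphism, with $\nabla\ell_p=p$ and $\Delta\ell_p=0$. If $p\neq0$, its level sets are called vertical hyperplanes. We denote by $\sigma_P$ the Euclidean surface measure on such a hyperplane $P$. Functions and measures are rescaled by
\[
u_{x,r}(y)=r^{-1}u(x\,D_ry),\qquad\mu_{x,r}(S)=r^{-N}\mu(x\,D_rS).
\]
If $\Delta u=\mu$, then $\Delta u_{x,r}=\mu_{x,r}$.

The next result is a special case of Whitney's extension theorem in $\He^n$.

\begin{lema}[{\cite[Th.~6.8]{FSS}}]\label{lema:whitney}
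Let $K\subset\He^n$ be compact and let $\nu:K\to\R^{2n}$ be continuous with $|\nu|=1$. Suppose that $\ell_{\nu(x)}(x^{-1}y)=o(d(x,y))$ as $d(x,y)\to0$, uniformly for $x,y\in K$. Then there is a continuous function $f$ on $\He^n$, with $\nabla f$ continuous, such that $f=0$ and $\nabla f=\nu$ on $K$. In particular, $K$ lies in an $\He$-regular hypersurface.
\end{lema}

The Besicovitch covering theorem fails for the metric $d$, so we prove the differentiation statement that we need.

\begin{lema}\label{lema:diff}
Let $\mu$ be a Radon measure and $\lambda$ a signed Radon measure in an open set $O$. Let $\lambda=m\mu+\lambda_0$ be the Lebesgue decomposition. Let $E\subset O$ be a compact set such that $\mu(B(x,r))\leq Mr^s$ for $x\in E$ and $r\leq r_0$. Then
\[
|\lambda-m(x)\mu|(B(x,r))=o(r^s)\quad\text{as }r\to0,\qquad\text{for $\mu$-a.e. }x\in E .
\]
In particular, if $|\lambda|(E)=0$, then $|\lambda|(B(x,r))=o(r^s)$ for $\mu$-a.e.\ $x\in E$.
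\end{lema}

\begin{proof}
We may assume that the measures are finite. For any finite measure $\sigma\geq0$ and $a>0$, the $5r$-covering lemma gives
\[
\mu(E\cap\{\Theta^{s,*}_\sigma>a\})\leq5^sM\|\sigma\|/a .
\]
Given $\varepsilon>0$, choose a continuous $m'$ with $\|m-m'\|_{L^1(\mu)}<\varepsilon$, and a compact $\mu$-null set $K$ with $|\lambda_0|(O\setminus K)<\varepsilon$. Put $\sigma=|m-m'|\mu+\chi_{O\setminus K}|\lambda_0|$. For $x\in E\setminus K$,
\[
\limsup_{r\to0}r^{-s}|\lambda-m(x)\mu|(B(x,r))\leq\Theta^{s,*}_\sigma(x)+M|m(x)-m'(x)| .
\]
So the left side exceeds $2a$ on a subset of $E$ of measure at most $C_sM\varepsilon/a$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Harmonic measure}

The words harmonic and subharmonic refer to $\Delta$, and subharmonic functions are upper semicontinuous. The fundamental solution of $-\Delta$ is $\Gamma(x,y)=c_nd(x,y)^{1-N}$. If $u$ is subharmonic in a ball $B$ and $\mu=\Delta u$ is finite there, then $u+\int_B\Gamma(\cdot,y)\,d\mu(y)$ is harmonic in $B$. Harmonic functions are smooth and satisfy the strong maximum principle, the scale invariant Harnack inequality, and the estimates
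\begin{equation}\label{eq:interior}
\sup_{B(x,2r)}|\nabla^kh|\leq C_k\,r^{-k-N-1}\int_{B(x,3r)}|h|,\qquad k\geq0 .
\end{equation}
See \cite{BLU} for these facts.

Let $\Omega$ be open. Start the diffusion generated by $\Delta$ at $x$, and let $\omega^x$ be its distribution at the first positive time at which it hits $\He^n\setminus\Omega$. For $o\in\Omega$, the measure $\omega=\omega^o$ is the harmonic measure with pole $o$. For bounded $\Omega$ it is the measure that represents the Perron solution at $o$. The Green function
\[
u(x)=\Gamma(x,o)-\int\Gamma(x,y)\,d\omega(y)
\]
is subharmonic in $\He^n\setminus\{o\}$, and there it satisfies
\begin{equation}\label{eq:green}
\Delta u=\omega,\qquad u\geq0,\qquad u=0\quad\omega\text{-a.e.}
\end{equation}
The last two properties are classical \cite[Chapters II and VI]{BG}. Indeed, Hunt's identity gives
\[
\int\Gamma(x,y)\,d\omega^o(y)=\int\Gamma(o,y)\,d\omega^x(y)\leq\Gamma(o,x),
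\]
with equality if $\omega^x=\delta_x$. Since $\Gamma$ is symmetric, $\omega^x=\delta_x$ for all $x\notin\Omega$ outside a polar set, and $\omega$ does not charge polar sets.

\begin{lema}\label{lema:growth}
Let $u\geq0$ be subharmonic in $B(x,2R)$, with $u(x)=0$ and $\mu=\Delta u$. Then
\[
u(y)\leq CR\sup_{0<r\leq2R}\Theta_\mu(x,r)\qquad\text{whenever }d(x,y)\leq R .
\]
\end{lema}

\begin{proof}
Let $M$ be the supremum, which we may assume finite. The function $h=u+\int_{B(x,2R)}\Gamma(\cdot,y)\,d\mu(y)$ is harmonic in $B(x,2R)$, and $h\geq u\geq0$. Summing over dyadic annuli we get $h(x)\leq CMR$. Now apply Harnack's inequality.
\end{proof}

\section{Key theorem}

Let $O\subset\He^n$ be open, let $E\subset\He^n$ be closed and nonempty, and put $\rho=d(\cdot,E)$. We say that a continuous function $w:O\to[0,\infty)$ is \emph{$A$-admissible} in $O$, relative to $E$, if it vanishes on $E\cap O$, is smooth in $O\setminus E$, and satisfies
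\begin{gather*}
|\nabla^kw|\leq A\rho^{1-k}\quad\text{in }O\setminus E,\qquad0\leq k\leq3,\\
\EE_w:=|\Delta w|+\rho\,|\nabla\Delta w|+\rho^2|T\Delta w|\in L^1_\loc(O).
\end{gather*}
Here and below, the derivatives of $w$ are computed pointwise in $O\setminus E$ and are extended by zero to $E$. Since $w\geq0$, we have $\nabla w=0$ on $\{w=0\}$. Integration along horizontal curves shows that $w$ is $CA$-Lipschitz in every ball $B$ with $CB\subset O$. The rescalings $w_{x,r}$ are $A$-admissible too, and the measure $\EE_w\,dy$ rescales by the rule $\mu\mapsto\mu_{x,r}$.

Let $F$ be a homogeneous polynomial of degree $k\geq4$ on $\R^{2n}$. Denote its gradient by $F'$, and put $L(p)=p\cdot JF'(p)$. We evaluate $F$, $F'$, $L$ and $L'$ at $\nabla w$ and define
\begin{align*}
W_F[w]&=F\nabla w-w\nabla(F(\nabla w))+2w\,Tw\,JF'-\tfrac2{k-1}\,w\,Tw\,L',\\
\lambda_F[w]&=\dv W_F[w]+\tfrac2{k-1}\,T(wL).
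\end{align*}
The field $W_F[w]$ is bounded, and $\lambda_F[w]$ is understood as a distribution in $O$.

\begin{teo}\label{teo:key}
Let $w$ be $A$-admissible in $O$. Then the following hold.
\begin{enumerate}[label=\alph*)]
\item The function $w|\nabla w|^2|\nabla^2w|^2$ belongs to $L^1_\loc(O)$.
\item If $\nabla w$ is continuous in $O$, then for every $0\leq\zeta\in C_c^\infty(O)$,
\[
-\int|\nabla w|^4\nabla w\cdot\nabla\zeta\leq C\int\zeta\,\EE_w+C\int w|\nabla^2w|\big(|\nabla w||\nabla\zeta|+w|\Delta\zeta|\big),
\]
with $C=C(n,A)$.
\item For every $F$ as above, $\lambda_F[w]$ is a signed Radon measure in $O$.
\end{enumerate}
\end{teo}

We first prove a pointwise inequality. For a smooth function $w$, write
\[
g=|\nabla w|^2,\qquad\tau=Tw,\qquad f=\Delta w,\qquad H=(X_iX_jw)_{i,j}.
\]
Then $H-H^T=\tau J$ and $\nabla g=2H\nabla w$. Consider the fields
\begin{gather*}
V_1=\tfrac14\big(w\nabla(g^2)-g^2\nabla w\big),\qquad V_2=wg\tau J\nabla w,\qquad V_3=w^2\tau J\nabla g,\\
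V_4=w^2\tau^2\nabla w,\qquad V_5=w^3\tau\nabla\tau .
\end{gather*}
Put $\gamma=3/5$ if $n=1$ and $\gamma=1$ if $n\geq2$, and let
\[
V[w]=V_1-2V_2-\tfrac32V_3+\tfrac32(n-\gamma)V_4+\gamma V_5 .
\]

\begin{lema}\label{lema:pointwise}
At every point where $w\geq0$,
\[
\dv V[w]\geq c\,wg|H|^2-C\Big((g^2+w^2|H|^2)|f|+wg^{3/2}|\nabla f|+w^3|H||Tf|\Big),
\]
where $c$ and $C$ depend only on $n$.
\end{lema}

\begin{proof}
By \eqref{eq:comm2},
\[
\tfrac12\Delta g=|H|^2+2\{\tau,w\}+\nabla w\cdot\nabla f .
\]
Also $\Delta\tau=Tf$ and $Tg=2\nabla w\cdot\nabla\tau$. Using \eqref{eq:comm1}, we find
\begin{align*}
\dv V_1&=\tfrac12w|\nabla g|^2+wg|H|^2+2wg\{\tau,w\}+wg\nabla w\cdot\nabla f-\tfrac14g^2f,\\
\dv V_2&=wg\{\tau,w\}+w\tau\{g,w\}+n\,wg\tau^2,\\
\dv V_3&=w^2\{\tau,g\}-2w\tau\{g,w\}+2n\,w^2\tau\nabla w\cdot\nabla\tau,\\
\dv V_4&=2wg\tau^2+2w^2\tau\nabla w\cdot\nabla\tau+w^2\tau^2f,\\
\dv V_5&=w^3|\nabla\tau|^2+3w^2\tau\nabla w\cdot\nabla\tau+w^3\tau\,Tf .
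\end{align*}
In $\dv V[w]$ the terms $wg\{\tau,w\}$ cancel, and so do the terms $w^2\tau\nabla w\cdot\nabla\tau$. Up to errors allowed by the statement, $\dv V[w]$ therefore equals $wQ$, where
\begin{equation}\label{eq:Q}
Q=g|H|^2+\tau\{g,w\}+\tfrac12|\nabla g|^2-\tfrac32w\{\tau,g\}+\gamma w^2|\nabla\tau|^2+(n-3\gamma)g\tau^2 .
\end{equation}

We claim that
\begin{equation}\label{eq:algebra}
g|H|^2+\tau\{g,w\}\geq
\begin{cases}
\frac12|\nabla g|^2+g\tau^2-2g|H||f|,&n=1,\\[2pt]
\frac14|\nabla g|^2+\frac{n+1}2g\tau^2,&n\geq2 .
\end{cases}
\end{equation}
This is trivial if $g=0$. Otherwise put $e=\nabla w/|\nabla w|$, $e'=-Je$, $a=e\cdot He$ and $b=e'\cdot He$. Then
\[
|\nabla g|^2=4g|He|^2,\qquad\{g,w\}=-2gb,\qquad e\cdot He'=b+\tau .
\]
The orthogonal complement of $e$ and $e'$ is invariant under $J$. The corresponding block of $H$ has antisymmetric part $\frac\tau2J$, whose squared norm is $\frac{n-1}2\tau^2$. Hence
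\begin{align*}
|H|^2-2b\tau&\geq|He|^2+(b+\tau)^2+(e'\cdot He')^2+\tfrac{n-1}2\tau^2-2b\tau\\
&=|He|^2+b^2+(e'\cdot He')^2+\tfrac{n+1}2\tau^2 .
\end{align*}
This proves \eqref{eq:algebra} for $n\geq2$. For $n=1$ we use in addition that $e'\cdot He'=f-a$ and $a^2+b^2=|He|^2$.

Put $Y=|\nabla g|$ and $Z=w|\nabla\tau|$. From \eqref{eq:Q} and \eqref{eq:algebra} we get
\[
Q\geq
\begin{cases}
Y^2-\frac32YZ+\frac35Z^2+\frac15g\tau^2-2g|H||f|,&n=1,\\[2pt]
\frac34Y^2-\frac32YZ+Z^2+\frac{3n-5}2g\tau^2,&n\geq2 .
\end{cases}
\]
Both quadratic forms in $(Y,Z)$ are positive definite, because $\frac94<\frac{12}5$ and $\frac94<3$. Thus
\[
Y^2+Z^2+g\tau^2\leq C\big(Q+2g|H||f|\big).
\]
On the other hand, \eqref{eq:Q} shows that $g|H|^2\leq Q+C(Y^2+Z^2+g\tau^2)$. So $Q\geq c\,g|H|^2-2g|H||f|$. We multiply by $w$ and use $2wg|H|\leq g^2+w^2|H|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:key}]
Let $Dw$ be the Euclidean gradient of $w$. By Sard's theorem, for almost every $\eta>0$ we have $Dw\neq0$ on $\{w=\eta\}$. We consider only such levels. Let $\sigma_\eta$ be the Euclidean surface measure on $\{w=\eta\}$ divided by $|Dw|$, and put $\mu_\eta=g\,\sigma_\eta$. For $\zeta\in C_c^\infty(O)$ and a field $W$ that is smooth in $\{w>0\}$, the divergence theorem reads
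\begin{equation}\label{eq:gauss}
\int_{\{w>\eta\}}(\zeta\dv W+W\cdot\nabla\zeta)=-\int\zeta\,W\cdot\nabla w\,d\sigma_\eta .
\end{equation}
Taking $W=\nabla w$ and $\zeta\geq0$, we obtain a bound that does not depend on $\eta$:
\begin{equation}\label{eq:flux}
\int\zeta\,d\mu_\eta\leq A\int|\nabla\zeta|+\int\zeta\,\EE_w .
\end{equation}

In $\{w>\eta\}$ we have $0<w-\eta\leq w\leq A\rho$. So Lemma \ref{lema:pointwise} gives
\[
\dv V[w-\eta]\geq c\,(w-\eta)g|H|^2-C\EE_w
\]
there. Since $V_5=\frac12\nabla(w^3\tau^2)-\frac32V_4$, we can write
\[
V[w-\eta]=-\tfrac14g^2\nabla w+V'+\nabla\Phi,\qquad\Phi=\tfrac\gamma2(w-\eta)^3\tau^2 ,
\]
where $V'$, $\Phi$ and $\nabla\Phi$ vanish on $\{w=\eta\}$. Since $|\nabla w|$ and $w|H|$ are bounded, we also have $|V'|\leq Cw|H||\nabla w|$ and $|\Phi|\leq Cw^2|H|$ in $\{w>\eta\}$. We apply \eqref{eq:gauss} to $V[w-\eta]$ and integrate $\nabla\Phi\cdot\nabla\zeta$ by parts once more. For $\zeta\geq0$ the result is
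\begin{equation}\label{eq:energy}
\begin{aligned}
c\int\zeta\,(w-\eta)^+g|H|^2&-\frac14\int_{\{w>\eta\}}g^2\nabla w\cdot\nabla\zeta
\leq\frac14\int\zeta g^2\,d\mu_\eta\\
&+C\int\zeta\,\EE_w+C\int w|H|\big(|\nabla w||\nabla\zeta|+w|\Delta\zeta|\big).
\end{aligned}
\end{equation}
By \eqref{eq:flux}, all the terms except possibly the first stay bounded as $\eta\to0$. Monotone convergence gives a).

If $\nabla w$ is continuous, then, as it vanishes on $\{w=0\}$, the supremum of $g$ on $\{w=\eta\}\cap\supp\zeta$ tends to $0$ with $\eta$. So $\int\zeta g^2d\mu_\eta\to0$ by \eqref{eq:flux}, and b) follows from \eqref{eq:energy}.

To prove c), put $\tilde w=w-\eta$. Write $\equiv$ for equality in $\{w>\eta\}$ up to terms bounded by $C(wg|H|^2+\EE_w)$, with $C$ independent of $\eta$. The polynomials $F$ and $L$ are homogeneous of degree $k\geq4$, so their second derivatives at $\nabla w$ are bounded by $Cg$. By \eqref{eq:comm2} and Euler's identity,
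\begin{align*}
\dv\big(F\nabla w-\tilde w\nabla(F(\nabla w))\big)&\equiv-2\tilde w\,\nabla\tau\cdot JF',\\
\dv(\tilde w\tau JF')&\equiv\tilde w\,\nabla\tau\cdot JF'+\tau L,\\
\dv(\tilde w\tau L')&\equiv\tilde w\,\nabla\tau\cdot L'+k\tau L,\\
T(\tilde wL)&=\tilde w\,\nabla\tau\cdot L'+\tau L .
\end{align*}
Thus $\dv W_F[\tilde w]+\frac2{k-1}T(\tilde wL)\equiv0$. On $\{w=\eta\}$ we have $W_F[\tilde w]=F\nabla w$ and $\tilde wL=0$. Hence, for all $\zeta\in C_c^\infty(O)$,
\[
\Big|\int_{\{w>\eta\}}\big(W_F[\tilde w]\cdot\nabla\zeta+\tfrac2{k-1}\tilde wL\,T\zeta\big)\Big|
\leq C\int|\zeta|\,d\mu_\eta+C\int|\zeta|\,(wg|H|^2+\EE_w).
\]
The left side tends to $|\langle\lambda_F[w],\zeta\rangle|$ as $\eta\to0$. If $\zeta$ is supported in a compact set $K\subset O$, the right side is at most $C_K\|\zeta\|_\infty$, by a) and \eqref{eq:flux}. This proves c).
\end{proof}

The next lemma allows us to pass to the limit in Theorem \ref{teo:key}.

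\begin{lema}\label{lema:conv}
Let $w_j$ be $A$-admissible in $O_j$, and suppose that each compact subset of an open set $O$ lies in $O_j$ for large $j$. Suppose that $w_j\to v$ locally uniformly in $O$ and $\EE_{w_j}\to0$ in $L^1_\loc(O)$. Then $v$ is harmonic in $\{v>0\}$, and $\nabla^kw_j\to\nabla^kv$ locally uniformly in that set for $k\leq2$. Moreover, $\chi_{\{v=0\}}\nabla w_j\to0$ in $L^2_\loc(O)$.
\end{lema}

\begin{proof}
The distance functions satisfy $\rho_j\geq w_j/A$. So on compact subsets of $\{v>0\}$ the derivatives $\nabla^kw_j$, $k\leq3$, are uniformly bounded for large $j$. The first assertions follow from the Arzel\`a--Ascoli theorem. Let $K\subset O$ be compact, let $\zeta\geq\chi_K$ be a test function, and let $\varepsilon>0$. For large $j$, the coarea formula and \eqref{eq:flux} give
\[
\int_{K\cap\{v=0\}}|\nabla w_j|^2\leq\int_{\{0<w_j<\varepsilon\}}\zeta|\nabla w_j|^2\leq\varepsilon\Big(A\int|\nabla\zeta|+\int\zeta\,\EE_{w_j}\Big).\qedhere
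\]
\end{proof}

\section{Reduction to admissible functions}

The Green function need not be smooth, or even continuous, outside the set $E$ on which we control the density ratios. We now delete the part of the boundary that lies outside $E$. As in \cite{LT}, the error is bounded by the measure of the deleted part.

\begin{lema}\label{lema:delete}
Let $B$ be a ball, let $E$ be a compact set that meets $B$, and put $\rho=d(\cdot,E)$. Let $u$ be subharmonic in $3B$, with $0\leq u\leq M\rho$, and suppose that $\mu=\Delta u$ is finite in $3B$. Then there is a function $w$ that is $CM$-admissible in $2B$, relative to $E$, such that $w\geq u$ and
\begin{equation}\label{eq:delete}
\int_{2B\setminus E}\Big(\EE_w+\frac{w-u}{\rho^2}\Big)\leq C\mu(3B\setminus E).
\end{equation}
Here $C=C(n)$. If $u/\rho\to0$ uniformly in $3B\setminus E$ as $\rho\to0$, then $\nabla w$ is continuous in $2B$.
\end{lema}

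\begin{proof}
Cover $\He^n\setminus E$ by balls $B_i=B(y_i,r_i)$ with $r_i=\rho(y_i)/100$, such that the balls $\frac15B_i$ are disjoint. The balls $20B_i$ have bounded overlap, and $\rho$ is comparable to $r_i$ in $20B_i$. Let $\varphi_i\in C_c^\infty(2B_i)$ be a nonnegative partition of unity with $|\nabla^k\varphi_i|\leq C_kr_i^{-k}$.

We keep only the indices $i$ for which $2B_i$ meets $2B$. For these, $r_i\leq3r(B)/98$, and so $20B_i\subset3B\setminus E$. Write $j\sim i$ if $2B_j$ meets $2B_i$. In that case $98r_i\leq102r_j$, and hence $3B_i\subset10B_j$.

Put $m_i=\mu(10B_i)$ and $M_i=\sup_{20B_i}u/\rho\leq M$. Testing $\Delta u$ against a bump function, we get $m_i\leq CM_ir_i^N$. The function
\[
h_i=u+\int_{10B_i}\Gamma(\cdot,y)\,d\mu(y)
\]
is harmonic in $10B_i$ and satisfies
\begin{equation}\label{eq:hi}
h_i\geq u,\qquad\int_{10B_i}(h_i-u)\leq Cr_i^2m_i .
\end{equation}
By \eqref{eq:interior} and \eqref{eq:hi}, in $2B_i$ we have, for $j\sim i$ and $k\geq0$,
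\begin{equation}\label{eq:hij}
|\nabla^kh_i|\leq C_kM_ir_i^{1-k},\qquad|\nabla^k(h_j-h_i)|\leq C_kr_i^{1-N-k}(m_i+m_j).
\end{equation}

Define $w=\sum_j\varphi_jh_j$ in $2B\setminus E$, and $w=0$ on $E$. Then $w\geq u$. The first bound in \eqref{eq:hij} gives
\[
|\nabla^kw|\leq C_k\,\rho^{1-k}\max_{j\sim i}M_j\qquad\text{in }2B_i\cap2B .
\]
This proves the pointwise bounds required for admissibility, and also the last assertion of the lemma. In $2B_i\cap2B$ we have
\[
\Delta w=\sum_{j\sim i}\Delta\big(\varphi_j(h_j-h_i)\big).
\]
So the second bound in \eqref{eq:hij} gives $\EE_w\leq Cr_i^{-N-1}\sum_{j\sim i}m_j$ there. Since $\sum_im_i\leq C\mu(3B\setminus E)$, this estimate and \eqref{eq:hi} yield \eqref{eq:delete}.
\end{proof}

\section{Proof of Theorems \ref{teo:main} and \ref{teo:local}}

The only properties of the Green function that we use are those in \eqref{eq:green}. So we work with general nonnegative subharmonic functions.

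\subsection{Points of positive density}

\begin{lema}\label{lema:positive}
Let $u\geq0$ be subharmonic in an open set $U$, let $\mu=\Delta u$, and let
\[
S_0=\{x\in U:u(x)=0,\ 0<\Theta^*_\mu(x)<\infty\}.
\]
Then $\mu|_{S_0}$ is $\He$-rectifiable, and $\lim_{r\to0}\Theta_\mu(x,r)$ exists for $\mu$-a.e.\ $x\in S_0$.
\end{lema}

\begin{proof}
Up to a $\mu$-null set, $S_0$ is a countable union of compact sets $E$ of the following kind: $E$ lies in a ball $B$ with $10B\subset U$, and $\Theta_\mu(x,r)$ is bounded for $x\in E$ and $r\leq8r(B)$. Fix such a set. Given $y\in3B\setminus E$, we apply Lemma \ref{lema:growth} at a point of $E$ nearest to $y$. This gives $u\leq M\rho$ in $3B$ for some $M$. Let $w$ be the function provided by Lemma \ref{lema:delete}.

By \eqref{eq:delete} and Theorem \ref{teo:key} a),
\[
\sigma=\chi_{2B\setminus E}\Big(w|\nabla w|^2|\nabla^2w|^2+\EE_w+\frac{w-u}{\rho^2}\Big)\,dy
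\]
is a Radon measure in $2B$, and $\sigma(E)=0$. By Lemma \ref{lema:diff} and Theorem \ref{teo:key} c), for $\mu$-a.e.\ $x\in E$ there are numbers $m_F$ such that
\begin{equation}\label{eq:goodpoint}
\sigma(B(x,r))=o(r^N),\qquad|\lambda_F[w]-m_F\mu|(B(x,r))=o(r^N)
\end{equation}
for all monomials $F$ of degree at least four. Fix such a point $x$.

A \emph{blow-up} is a locally uniform limit $v$ of functions $w_j=w_{x,r_j}$ with $r_j\to0$. Every sequence $r_j\to0$ has a subsequence along which such a limit exists, and $v(0)=0$. The measure $\sigma$ associated with the rescaled functions is $\sigma_{x,r_j}$, and $\lambda_F[w_j]=(\lambda_F[w])_{x,r_j}$. So, by \eqref{eq:goodpoint}, Lemma \ref{lema:conv} applies to $w_j$. Since the rescaled distance functions are locally bounded, we also get $u_{x,r_j}\to v$ in $L^1_\loc$. Hence $\mu_{x,r_j}\to\Delta v$ weakly. As $\Theta^*_\mu(x)>0$, some blow-up is nonzero.

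\medskip
\noindent\textbf{Step 1: blow-ups are piecewise linear.}
By \eqref{eq:goodpoint} and Lemma \ref{lema:conv}, we have $|\nabla v||\nabla^2v|=0$ in $\{v>0\}$. Let $O$ be a component of this set. Then $|\nabla v|$ is constant in $O$. Whether this constant vanishes or not, $\nabla^2v=0$ in $O$. So $v=\ell_p-a$ in $O$ for some $p\in\R^{2n}$ and $a\in\R$.

The set $\partial O$ is nonempty and $v$ vanishes on it. Thus $p\neq0$, and $O$ is open and closed in the half-space $\{\ell_p>a\}$. So $O$ equals this half-space, and $a\geq0$ because $v(0)=0$. We call $p$ the slope of $O$. Since the components are disjoint, there are at most two of them. If there are two, their slopes have opposite directions.

\medskip
\noindent\textbf{Step 2: the slopes do not depend on the blow-up.}
We have
\[
\big|W_F[w_j]-F(\nabla w_j)\nabla w_j\big|\leq Cw_j|\nabla^2w_j||\nabla w_j|,
\]
and $w_j|\nabla^2w_j|$ is bounded. So Lemma \ref{lema:conv} and Step 1 show that $W_F[w_j]\to F(\nabla v)\nabla v$ and $w_jL(\nabla w_j)\to vL(\nabla v)$ in $L^1_\loc$. The last function does not depend on $t$. Therefore \eqref{eq:goodpoint} gives $\dv(F(\nabla v)\nabla v)=m_F\Delta v$. If $p_O$ denotes the slope of $O$, this says that
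\begin{equation}\label{eq:moments}
\sum_OF(p_O)\,|p_O|\,\sigma_{\partial O}=m_F\sum_O|p_O|\,\sigma_{\partial O}.
\end{equation}
For a hyperplane $P$ that bounds some component, consider the probability measure
\[
\pi_P=\frac{\sum_{\partial O=P}|p_O|\,\delta_{p_O}}{\sum_{\partial O=P}|p_O|}
\]
on $\R^{2n}\setminus\{0\}$. By \eqref{eq:moments}, $\int F\,d\pi_P=m_F$. So the numbers $m_F$ determine all the moments of the finitely supported measure $|p|^4d\pi_P(p)$. Hence $\pi_P=\pi$ depends neither on $v$ nor on $P$.

Two components with different boundaries would give two different Dirac masses, so this case does not occur. If $\pi$ has two atoms $p$ and $q$, the only nonzero blow-up is $v_0=\ell_p^++\ell_q^+$. If $\pi=\delta_p$, each nonzero blow-up equals $(\ell_p-a)^+$ for some $a\geq0$. In this case we put $q=0$ and $v_0=\ell_p^+$.

\medskip
\noindent\textbf{Step 3: the only blow-up is $v_0$.}
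Consider the continuous function $\psi(r)=\int_{B(0,1)}w_{x,r}$, and put $\psi_0=\int_{B(0,1)}v_0$. Dilations of blow-ups are blow-ups, so $\limsup_{r\to0}\psi(r)=\psi_0$ by Step 2. It suffices to prove that $\psi(r)\to\psi_0$.

If this fails, fix $\kappa$ with $\liminf_{r\to0}\psi(r)<\kappa<\psi_0$, and take $s_j\to0$ with $\psi(s_j)\to\psi_0$. Let $r_j$ be the smallest $r>s_j$ with $\psi(r)=\kappa$. Then $r_j\to0$ and $\psi\geq\kappa$ in $[s_j,r_j]$. Along a subsequence, $w_{x,r_j}$ converges to a blow-up whose integral over $B(0,1)$ is $\kappa\in(0,\psi_0)$. This blow-up must be $(\ell_p-a)^+$ with $a>0$. Consequently
\[
\psi(\theta r_j)\to\int_{B(0,1)}(\ell_p-a/\theta)^+\qquad\text{uniformly for }\tfrac12\leq\theta\leq1 .
\]
The limit is at most $\kappa$, and it is smaller than $\kappa$ for $\theta=\frac12$. So $s_j>r_j/2$ for large $j$, and then $\limsup_j\psi(s_j)\leq\kappa$. This is a contradiction.

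\medskip
\noindent\textbf{Step 4: rectifiability.}
We have shown that for $\mu$-a.e.\ $x\in E$,
\begin{equation}\label{eq:tangent}
\mu_{x,r}\to(|p|+|q|)\,\sigma_{P_x}\quad\text{weakly as }r\to0,\qquad P_x=\{\ell_p=0\}.
\end{equation}
In particular, $\Theta_\mu(x,r)$ has a positive limit. By \eqref{eq:tangent}, $P_x$ depends measurably on $x$, and we choose a measurable unit vector $\nu(x)$ with $P_x=\{\ell_{\nu(x)}=0\}$.

By the theorems of Lusin and Egorov, almost all of $E$ is covered by countably many compact sets $K\subset E$ on which \eqref{eq:tangent} holds, $\nu$ is continuous, and $\Theta_\mu(\cdot,r)\geq c_K>0$ for $r\leq c_K$. Let $x\in K$, let $y_j\in K\setminus\{x\}$ tend to $x$, and put $r_j=d(x,y_j)$. The lower density bound shows that every limit point of $D_{1/r_j}(x^{-1}y_j)$ lies in the support $P_x$ of the limit measure. Thus
\[
\ell_{\nu(x)}(x^{-1}y)=o(d(x,y))\qquad\text{as }y\to x,\ y\in K .
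\]
By Egorov's theorem again, this holds uniformly on compact subsets that exhaust $K$ in measure. By Lemma \ref{lema:whitney}, each of them lies in an $\He$-regular hypersurface. Finally, $\mu|_{S_0}\ll\HH^N$ by \eqref{eq:dens}.
\end{proof}

\subsection{The touching point argument}

The next lemma plays the role of the touching point argument of \cite[Section 5.3]{LT}. Its last part is a variant of the usual proof of linear behavior at a point with a tangent ball; compare \cite[Chapter 11]{CS}.

\begin{lema}\label{lema:touch}
Let $v\geq0$ be Lipschitz in a neighborhood of $\overline{B(x_0,1/2)}$ and harmonic in $\{v>0\}$, and suppose that $x_0\in\partial\{v>0\}$. Then there are points $x_j\to\xi\in B(x_0,1/2)$, radii $r_j\to0$, a unit vector $e$, and numbers $\alpha>0$ and $\beta\geq0$ such that
\[
v_{x_j,r_j}\to\alpha\ell_e^++\beta\ell_e^-\qquad\text{locally uniformly in }\He^n .
\]
\end{lema}

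\begin{proof}
Let $Z=\{v=0\}\cap\overline{B(x_0,1/2)}$ and $\varrho=d(\cdot,Z)$. We claim that there is $y\in B(x_0,1/4)\setminus Z$ with a nearest point $\xi\in Z$ such that $y^{-1}\xi$ is not on the $t$-axis.

Suppose not. Then, for $y\in B(x_0,1/4)\setminus Z$ and every unit vector $e$,
\[
\varrho\big(y\,(\theta e,0)\big)^4\leq\varrho(y)^4+\theta^4 ,
\]
by the formula for the norm. The same inequality is clear for $y\in Z$. So along every oriented horizontal segment in $B(x_0,1/4)$, the continuous function $\varrho^4$ has nonpositive upper right derivative at each point. It is therefore constant on these segments, and hence in $B(x_0,1/4)$. Since $\varrho(x_0)=0$, this contradicts $x_0\in\partial\{v>0\}$.

Take $y$ and $\xi$ as in the claim, and put $R=d(y,\xi)<1/4$. The function $v$ is positive and harmonic in $B(y,R)$. By the maximum principle in an annulus, there is $c_0>0$ such that
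\[
v\geq c_0\big(d(y,\cdot)^{1-N}-R^{1-N}\big)\qquad\text{near }\xi .
\]
The right side is smooth near $\xi$ and vanishes at $\xi$. Its horizontal gradient $p$ at $\xi$ is not zero, because the horizontal gradient of the norm has length $|z|/\|(z,t)\|$.

Let $\mathcal T$ be the set of all locally uniform limits of functions $v_{x_j,r_j}$ with $x_j\to\xi$ and $r_j\to0$. Its elements are nonnegative, uniformly Lipschitz, and harmonic where they are positive. The set $\mathcal T$ is closed under rescalings and under locally uniform limits. Blowing up at $\xi$, we find $v_1\in\mathcal T$ with $v_1\geq\ell_p^+$. Put $e=p/|p|$, $\ell=\ell_e$, and
\[
\alpha=\inf_{\{\ell>0\}}v_1/\ell\ \geq|p| .
\]
Take a minimizing sequence $y_j$, and put $s_j=\ell(y_j)$ and $y_j'=y_j\,(-s_je,0)$. Since $\ell(y_j')=0$, the functions $(v_1)_{y_j',s_j}$ are bounded below by $\alpha\ell^+$. Their values at $(e,0)$ tend to $\alpha$. So a subsequence converges to some $v_2\in\mathcal T$ with $v_2\geq\alpha\ell^+$ and with equality at $(e,0)$. By the strong maximum principle, $v_2=\alpha\ell$ in $\{\ell\geq0\}$.

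Since $v_2$ is Lipschitz and vanishes on $\{\ell=0\}$, the number $\beta=\sup_{\{\ell<0\}}v_2/|\ell|$ is finite. If $\beta=0$ we are done. Otherwise, we rescale in the same way along a maximizing sequence. We obtain $v_3\in\mathcal T$ such that $v_3=\alpha\ell$ in $\{\ell\geq0\}$, and $v_3\leq\beta|\ell|$ in $\{\ell<0\}$ with equality at $(-e,0)$. The subset of $\{\ell<0\}$ where equality holds is relatively closed. It is also open, by the strong maximum principle, because $v_3$ is harmonic near each of its points. Hence $v_3=\alpha\ell^++\beta\ell^-$.
\end{proof}

\subsection{Points of vanishing density}

\begin{lema}\label{lema:zero}
For every $\Lambda\geq1$ there is $\delta=\delta(n,\Lambda)>0$ with the following property. Let $u\geq0$ be subharmonic in $12B$, let $\mu=\Delta u$ satisfy $\mu(B)>0$, and let
\[
G=\{x\in3B:u(x)=0,\ \Theta_\mu(x,r)\leq\Lambda\Theta_\mu(B)\text{ for }0<r\leq8r(B)\}.
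\]
If $\mu(3B\setminus G)\leq\delta\mu(B)$, then $\mu(G\cap\{\Theta^*_\mu>0\})\geq\delta\mu(B)$.
\end{lema}

\begin{proof}
Suppose that for every $k\geq4$ the statement with $\delta=1/k$ fails for some $u_k$, with measure $\mu_k$ and set $G_k$. We normalize so that $B=B(0,1)$ and $\mu_k(B)=1$. By Egorov's theorem, there are compact sets $E_k\subset G_k$ such that
\[
\mu_k(3B\setminus E_k)\leq3/k,\qquad\sup_{x\in E_k}\Theta_{\mu_k}(x,r)\to0\quad\text{as }r\to0 .
\]
In particular, $E_k$ meets $B$. Put $\rho_k=d(\cdot,E_k)$, so that $\rho_k<4$ in $3B$. By Lemma \ref{lema:growth}, $u_k\leq C\Lambda\rho_k$ in $3B$. By the same lemma, for each $k$ we have $u_k/\rho_k\to0$ uniformly as $\rho_k\to0$.

Lemma \ref{lema:delete} gives $C\Lambda$-admissible functions $w_k$ in $2B$, with $\nabla w_k$ continuous, such that
\begin{equation}\label{eq:small}
\int_{2B}\big(\EE_{w_k}+|w_k-u_k|\big)\leq C/k .
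\end{equation}
Along a subsequence, $w_k$ converges locally uniformly in $2B$ to a locally Lipschitz function $v\geq0$. By Lemma \ref{lema:conv}, $v$ is harmonic in $\{v>0\}$. By \eqref{eq:small}, $\mu_k\to\Delta v$ weakly in $2B$, and so $\Delta v(\overline B)\geq1$. Any point $x_0\in\overline B\cap\supp\Delta v$ belongs to $\partial\{v>0\}$.

Let $x_j$, $r_j$ and $v_*=\alpha\ell_e^++\beta\ell_e^-$ be given by Lemma \ref{lema:touch}. We choose $k_j\to\infty$ so fast that the functions $\tilde w_j=(w_{k_j})_{x_j,r_j}$ converge to $v_*$ locally uniformly, and $r_j^{-N}/k_j\to0$. Then $\int\EE_{\tilde w_j}\to0$ by \eqref{eq:small}.

Fix $0\leq\zeta\in C_c^\infty(\He^n)$ with $\zeta(0)>0$, and apply Theorem \ref{teo:key} b) to $\tilde w_j$. The functions $\tilde w_j|\nabla^2\tilde w_j|$ are uniformly bounded. By Lemma \ref{lema:conv}, they tend to $0$ pointwise in $\{v_*>0\}$, while $|\nabla\tilde w_j|+\tilde w_j\to0$ in $L^1(\{v_*=0\}\cap\supp\zeta)$. So the right side of the inequality tends to $0$. By the same lemma, the left side tends to
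\[
-\int|\nabla v_*|^4\nabla v_*\cdot\nabla\zeta=(\alpha^5+\beta^5)\int\zeta\,d\sigma_{\{\ell_e=0\}}>0 .
\]
This is a contradiction.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{teo:local}]
Let $u$ be the Green function. By \eqref{eq:green}, the sets called $G$ in Theorem \ref{teo:local} and in Lemma \ref{lema:zero} differ by an $\omega$-null set. So $G\cap\{u=0\}\cap\{\Theta^*_\omega>0\}$ has harmonic measure at least $\delta\omega(B)$. Since $\Theta^*_\omega$ is finite in $G$, Lemma \ref{lema:positive} applies to this set. Removing a null set from it, we obtain $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
By \eqref{eq:dens} and the hypotheses, $0<\Theta^{s,*}_\omega(x)<\infty$ for $\omega$-a.e.\ $x\in E$. If $s=N$, the conclusion follows from \eqref{eq:green} and Lemma \ref{lema:positive}.

Suppose that $s>N$. Choose a compact set $E'\subset E$ with $\omega(E')>0$, and $M,r_0>0$, such that $\omega(B(y,r))\leq Mr^s$ for $y\in E'$ and $r\leq r_0$. In particular, $\Theta^*_\omega=0$ on $E'$. We apply Lemma \ref{lema:diff} to $\lambda=\omega|_{\He^n\setminus E'}$. It gives a point $x\in E'$, a number $a>0$, and balls $B_j=B(x,r_j)$ with $r_j\to0$ such that
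\[
\omega(B_j)\geq ar_j^s,\qquad\omega(3B_j\setminus E')=o(r_j^s).
\]
For large $j$, $y\in E'$ and $r\leq8r_j$, we have
\[
\Theta_\omega(y,r)\leq M(8r_j)^{s-N}\leq\Lambda\,\Theta_\omega(B_j),\qquad\Lambda=8^{s-N}M/a .
\]
So Theorem \ref{teo:local} applies to $B_j$ for large $j$, with $\delta$ independent of $j$. The resulting set $S$ is disjoint from $E'$, since its points have positive density. Hence $\omega(3B_j\setminus E')\geq\delta ar_j^s$, which is a contradiction. Therefore $s=N$.
\end{proof}

\end{document}
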